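\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\tS}{\widetilde\Sigma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Absence of cusp forms for generic characters]
{Absence of Maass cusp forms for generic characters and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every non-compact hyperbolic surface of finite area and positive genus, a generic unitary character of the compactified surface admits no Maass cusp form at all. This establishes the disappearance of cusp forms predicted by Phillips and Sarnak for these character varieties, with no hypothesis on multiplicities or on $L$-values. As an application, almost all cyclic covers of large prime degree that are unramified over the compactified surface have no new cusp forms in a given spectral window. The proof continues the cuspidal spectrum analytically to non-unitary characters and follows it to infinity in a direction given by an odd theta characteristic.
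\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

The Laplacian of a non-compact hyperbolic surface of finite area has continuous spectrum $[1/4,\infty)$, and every eigenvalue in this interval belongs to a Maass cusp form. Selberg showed that for congruence groups the cusp forms are numerous enough to satisfy Weyl's law, cf.\ \cite{Iw}. Phillips and Sarnak \cite{PS85} discovered that cusp forms are unstable under deformation. This led to the conjecture that Selberg's picture is exceptional: unless a symmetry protects them, only finitely many cusp forms should exist at a generic point of a deformation space. See \cite{Sar} for a survey.

There are two natural deformations. One can move the group in Teichm\"uller space, or fix the group and move a unitary character, as Phillips and Sarnak did in \cite{PS94}. The established approach starts at an arithmetic point and shows that a given cusp form dissolves if a special value of a Dirichlet series is non-zero. In the Teichm\"uller setting, Wolpert \cite{Wol} and Luo \cite{Luo} proved that Weyl's law fails generically, under unproved hypotheses on eigenvalue multiplicities. Dissolving criteria for characters were studied further by Balslev and Venkov \cite{BV01}, and by Petridis and Risager \cite{PR}, who treat the deformations considered here.

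Unconditional results on the absence of all embedded eigenvalues are known outside the class of Fuchsian groups. Colin de Verdi\`ere \cite{CdV} obtained one for generic metrics of variable curvature, and Hillairet and Judge \cite{HJ} for generic hyperbolic triangles with a cusp, which do not tile the plane. To our knowledge, no cofinite Fuchsian group and unitary character with continuous spectrum were known to have only finitely many cusp forms. We show that this is the typical situation for every group of positive genus.

Let $\Gamma\subset PSL_2(\R)$ be a cofinite Fuchsian group which is not cocompact; elliptic elements are allowed. Let $X=\Gamma\backslash\HH$, and let $\Sigma$ be the compact Riemann surface obtained by filling in the cusps. We assume throughout that $\Sigma$ has genus $g\ge1$. Put
\[
T=\operatorname{Hom}(\pi_1(\Sigma),\C^*)\cong(\C^*)^{2g},\qquad
T_u=\operatorname{Hom}(\pi_1(\Sigma),U(1)).
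\]
Thus $T$ consists of the characters of $\Gamma$ which are trivial on parabolic and elliptic elements. A \emph{cusp form} with character $\chi\in T$ and eigenvalue $\lambda\in\C$ is a non-zero smooth function $v$ on $\HH$ with
\[
v\circ\gamma=\chi(\gamma)\,v\quad(\gamma\in\Gamma),\qquad \Delta v=\lambda v,
\]
which in each cusp is square integrable and has vanishing constant Fourier coefficient. Here $\Delta=-y^2(\partial_x^2+\partial_y^2)$.

\begin{Thm}\label{T:main}
For every $\Lambda>0$, the set $\cE_\Lambda$ of those $\chi\in T_u$ which admit a cusp form with eigenvalue at most $\Lambda$ is a compact subanalytic set of dimension at most $2g-1$. Consequently, outside a meagre set of Haar measure zero, a character $\chi\in T_u$ admits no cusp form.
\end{Thm}

For such $\chi$ the twisted Laplacian has no embedded eigenvalues, and its point spectrum consists of finitely many residual eigenvalues below $1/4$. The theorem applies, for instance, to the commutator subgroup of $PSL_2(\Z)$ and to every $\Gamma_0(N)$ of positive genus, where the trivial character satisfies Weyl's law. We deduce it from a statement about all complex characters.

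\begin{Thm}\label{T:codim}
For every $\lambda\in\C$, the set $\cC_\lambda$ of those $\chi\in T$ which admit a cusp form with eigenvalue $\lambda$ is a closed analytic subset of $T$ of complex codimension at least two.
\end{Thm}

There is also a consequence for untwisted Laplacians. A cyclic subgroup of $T_u$ of order $N$ determines a cyclic cover of $X$ of degree $N$, namely the one corresponding to the common kernel of its characters.

\begin{Thm}\label{T:covers}
Fix $\Lambda>0$ and let $N\to\infty$ through primes. For a proportion tending to one of the cyclic subgroups of $T_u$ of order $N$, every cusp form with eigenvalue at most $\Lambda$ on the associated cover is pulled back from $X$.
\end{Thm}

Our strategy comes from Braverman and Vertman \cite{BV}. They show that refined analytic torsion depends holomorphically on the representation. Since the unitary representations form a totally real submanifold of half the dimension, they can then carry a gluing formula from unitary to non-unitary representations. We apply this principle to cusp forms. If cusp forms existed for a positive measure set of unitary characters, they would persist along a complex hypersurface in $T$ with fixed eigenvalue. Such a hypersurface reaches infinity. There the eigenvalue equation degenerates to a pair of Cauchy--Riemann equations, and cuspidality becomes a condition of codimension two on theta divisors.

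The use of large complex characters goes back to Thomas \cite{Th}. On a torus with a regular potential, the behaviour at infinity of the set of characters with a given eigenvalue was described by Krichever \cite{Kr} and by Feldman, Kn\"orrer and Trubowitz \cite{FKT}. Holomorphic phases with critical points were used in inverse problems by Bukhgeim \cite{Bu} and by Guillarmou and Tzou \cite{GT}. We choose a phase whose differential has only zeros of even order, which decouples the two limiting equations at these zeros.

We do not treat characters that are non-trivial on some parabolic or elliptic element. Nor do we settle the conjecture for the trivial character on Teichm\"uller space.

\section{The cuspidal locus as an analytic set}\label{S:locus}

\subsection{The character variety}
Let $\cH=H^{1,0}\oplus H^{0,1}$ be the space of complex harmonic one-forms on $\Sigma$. For $\omega\in\cH$ put $\chi_\omega(\gamma)=\exp\int_\gamma\omega$. The map $\omega\mapsto\chi_\omega$ is a holomorphic covering $\cH\to T$, and $\chi_\omega$ is unitary exactly when $\Re\omega=0$.

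\subsection{Cusp forms on the compactified surface}
Let $\tS$ be the universal cover of $\Sigma$. A cusp form is invariant under all parabolic and elliptic elements. Hence it is a $\chi$-automorphic function on $\tS$, defined away from the points above the cusps. If $\rho|dz|^2$ is the hyperbolic metric in a local holomorphic coordinate, then away from cusps and elliptic points
\begin{equation}\label{E:eq}
\partial_z\partial_{\bar z}v=-\tfrac{\lambda}{4}\,\rho\,v .
\end{equation}

Fix an integer $e\geq2$ bounding the orders of the elliptic elements, and put $\theta=1-1/e\in(0,1)$.

\begin{Lem}\label{L:local}
A cusp form $v$ extends continuously to $\tS$ and vanishes above the cusps. In a holomorphic coordinate $z$ centred at any point $q$ we have $|dv|=O(|z|^{-\theta})$. Moreover, $\rho=O(|z|^{-2}\log^{-2}|z|)$ if $q$ is a cusp, and $\rho=O(|z|^{-2\theta})$ otherwise.
\end{Lem}

\begin{proof}
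In a cusp of width one, with $\lambda=1/4-\nu^2$,
\[
v=\sum_{n\ne0}c_n\sqrt y\,K_\nu(2\pi|n|y)e^{2\pi inx}.
\]
So $v$ and its first derivatives are $O(e^{-2\pi y})$. In the coordinate $z=e^{2\pi i(x+iy)}$ this gives $v=O(|z|)$ and $|dv|=O(1)$, and $\rho=|z|^{-2}\log^{-2}|z|$. At any other point we can take $z=\zeta^{e'}$, where $\zeta$ is a coordinate on $\HH$ and $1\le e'\le e$. Since $v$ and the metric are smooth in $\zeta$, we get $|dv|=O(|z|^{1/e'-1})$ and $\rho=O(|z|^{2/e'-2})$. The bounds are unaffected by a change of coordinate.
\end{proof}

\subsection{A holomorphic family of operators}

\begin{Prop}\label{P:analytic}
The set $\cC=\{(\chi,\lambda):\chi\in\cC_\lambda\}$ is a closed analytic subset of $T\times\C$.
\end{Prop}

\begin{proof}
Represent a basis of $H^1(\Sigma,\R)$ by closed forms $\beta_1,\dots,\beta_{2g}$ vanishing near the cusps and the elliptic points. For $w\in\C^{2g}$ put $\beta=\sum w_j\beta_j$, and let $f$ be a primitive of $\beta$ on $\HH$. Then $v=e^fu$ has character $\exp\int\beta$ if and only if $u$ is $\Gamma$-invariant. The $w_j$ are local holomorphic coordinates on $T$.

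Let $W=W^{1,2}(X)$ be the Sobolev space of the hyperbolic metric, and $W'$ its dual. Fix a height in the cusps above which all $\beta_j$ vanish. Let $\cD\subset W$ be the closed subspace of functions whose constant Fourier coefficients vanish above this height. The inclusion $\cD\subset L^2(X)$ is compact \cite{LP,CdV}. Define $A(w,\lambda):\cD\to W'$ by
\[
\langle A(w,\lambda)u,\phi\rangle=\int_X\Big((du+u\beta)\cdot(d\phi-\phi\beta)-\lambda u\phi\Big)\,d\mathrm{vol},
\]
where the dot is the complex bilinear extension of the metric.

A non-zero $u\in\cD$ lies in the kernel of $A(w,\lambda)$ exactly when $e^fu$ is a cusp form with eigenvalue $\lambda$. The family $A$ is polynomial in $(w,\lambda)$, and $A(0,-1)$ is an isometric embedding. The difference $A(w,\lambda)-A(0,-1)$ is compact, by the compactness of $\cD\subset L^2(X)$ and Rellich's lemma on the support of $\beta$. Hence $A(w,\lambda)$ has finite-dimensional kernel and closed range.

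Fix $(w_0,\lambda_0)$. Let $K$ be the kernel of $A(w_0,\lambda_0)$ and $\Pi$ the orthogonal projection onto its range. For nearby parameters, $\Pi A$ maps $K^\perp$ isomorphically onto that range. So $\ker\Pi A$ is the image of an injective map $J(w,\lambda):K\to\cD$ depending holomorphically on the parameters. Thus $A$ has a kernel if and only if the exterior power of $AJ:K\to W'$ of degree $\dim K$ vanishes. This describes $\cC$ locally as the common zero set of a family of holomorphic functions.
\end{proof}

\section{Theta characteristics and the limit set}\label{S:theta}

\subsection{The choice of a holomorphic one-form}
Fix a cusp $x_0\in\Sigma$.

\begin{Lem}\label{L:theta}
There is a holomorphic one-form $a$ on $\Sigma$ with $a(x_0)\neq0$ whose divisor is $2D$ for an effective divisor $D$ of degree $g-1$.
\end{Lem}

\begin{proof}
For $g=1$ any non-zero holomorphic form will do. In general, let $\alpha_1,\dots,\alpha_g$ be a normalized basis of $H^{1,0}$, and let $\vartheta[\delta]$ be the theta functions with half-integer characteristics. For odd $\delta$ the form
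\[
a_\delta=\sum_i\partial_i\vartheta[\delta](0)\,\alpha_i
\]
is either zero or has divisor twice an effective divisor \cite[Ch.~I--II]{Fay}, \cite[Ch.~IIIb, \S1]{Mum}.

By Lefschetz's theorem, the functions $\vartheta[\delta](2\,\cdot)$, with $\delta$ even or odd, embed the Jacobian in projective space \cite[Ch.~II, \S1]{Mum}. At the origin, the odd functions vanish and the even ones have zero gradient. Since the embedding is an immersion there, the gradients of the odd functions span $\C^g$. Hence the $a_\delta$ span $H^{1,0}$. The canonical system has no base point, so some $a_\delta$ is non-zero at $x_0$.
\end{proof}

We fix $a$ and $D$ from now on. Let $F$ be a primitive of $a$ on $\tS$.

\subsection{The limit set}
For $\chi\in T$, let $V(\chi)$ be the space of holomorphic one-forms $\varphi$ on $\tS$ which satisfy $\gamma^*\varphi=\chi(\gamma)\varphi$ and whose divisor is at least the preimage of $D$. Put
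\begin{align*}
\Theta&=\{\chi:\ V(\chi)\ne0\},\\
\Theta_0&=\{\chi:\ \text{some non-zero $\varphi\in V(\chi)$ vanishes above $x_0$}\}.
\end{align*}
Let $\cB\subset T\times T$ be the set of pairs $(\chi^+,\chi^-)$ for which at least one of the following holds:
\[
\chi^+\in\Theta_0;\qquad \overline{\chi^-}\in\Theta_0;\qquad
\chi^+\in\Theta\ \text{ and }\ \overline{\chi^-}\in\Theta.
\]

\begin{Lem}\label{L:codim}
For any $\chi^+,\chi^-\in T$, the set
\[
B=\{\omega\in\cH:\ (\chi^+\chi_\omega,\chi^-\chi_\omega)\in\cB\}
\]
is a closed analytic subset of $\cH$ of codimension at least two.
\end{Lem}

\begin{proof}
Let $L_\chi$ be the holomorphic line bundle of degree zero defined by $\chi$. Then $V(\chi)=H^0(K_\Sigma(-D)\otimes L_\chi)$, and this bundle has degree $g-1$. The effective classes of degree $d\le g$ form a subvariety of dimension $d$ of the $g$-dimensional variety $\operatorname{Pic}^d(\Sigma)$, which is empty for $d<0$. Taking $d=g-1$ and $d=g-2$, we see that $\Theta$ and $\Theta_0$ are the preimages under $\chi\mapsto L_\chi$ of subvarieties of $\operatorname{Pic}^0(\Sigma)$ of codimension one and at least two, respectively.

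Write $\omega=\omega'+\omega''\in H^{1,0}\oplus H^{0,1}$. The bundle $L_{\chi_\omega}$ depends only on $\omega''$, through a holomorphic covering $H^{0,1}\to\operatorname{Pic}^0(\Sigma)$. Likewise the bundle of $\overline{\chi_\omega}=\chi_{\bar\omega}$ depends only on $\omega'$, through an antiholomorphic covering. The preimage of an analytic set under either map is analytic of the same codimension.

Thus the first two conditions defining $\cB$ cut out sets of codimension at least two. The third cuts out the product of a hypersurface in $H^{1,0}$ and a hypersurface in $H^{0,1}$.
\end{proof}

\section{Cusp forms at infinity of the character variety}\label{S:infinity}

The analytic core of the paper is the following statement.

\begin{Thm}\label{T:limit}
Let $\chi_n\in\cC_\lambda$ and $\kappa_n\in\C$ with $|\kappa_n|\to\infty$. Suppose that
\[
\chi_n^+:=\chi_n\,\chi_{-\kappa_na}\longrightarrow\chi^+,\qquad
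\chi_n^-:=\chi_n\,\chi_{-\bar\kappa_n\bar a}\longrightarrow\chi^-
\quad\text{in }T.
\]
Then $(\chi^+,\chi^-)\in\cB$.
\end{Thm}

Let $v=v_n$ be corresponding cusp forms. We will show that, after normalization, the one-forms
\begin{equation}\label{E:phipsi}
\varphi=e^{-\kappa F}\,\partial v,\qquad \psi=e^{-\bar\kappa\bar F}\,\bar\partial v
\end{equation}
have a non-zero limit. They are automorphic with characters $\chi_n^+$ and $\chi_n^-$. We usually drop the index $n$, take $n$ large, and write $\tau=|\kappa|$. Constants $C$ do not depend on $n$, and $o(1)$ refers to $n\to\infty$.

\subsection{Choice of a weight}
Let $S\subset\Sigma$ be the finite set consisting of the zeros of $a$, the cusps and the elliptic points. For $q\in S$, let $k=k_q\ge0$ be its multiplicity in $D$, and put
\[
m=2k+1,\qquad \ell=\tau^{-1/m}.
\]
Choose a coordinate $z$ centred at $q$ with $\kappa a=\tau\,d(z^m)$. It is obtained from a fixed coordinate by a rotation, so $|z|$ does not depend on $n$.

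Fix $R<1/4$ so small that the discs $U_q=\{|z|<2R\}$ have disjoint closures inside the coordinate charts. We call $\{|z|\le R\}$ the \emph{inner disc}, and use the same notation for lifts to $\tS$. One-forms are measured in a fixed smooth conformal metric on $\Sigma$ equal to $|dz|^2$ on each $U_q$. Define
\[
\sigma=(|z|+\ell)^k\,(1+\ell/|z|)^\theta\ \text{ on }U_q,\qquad \sigma=1\ \text{ elsewhere}.
\]

Let $h$ be the real harmonic function on $\tS$ which vanishes at a fixed base point and satisfies $h\circ\gamma-h=\log|\chi_n^+(\gamma)|$. Since $\chi_n^+$ converges, $dh$ is uniformly bounded, and $h$ is uniformly bounded on compact sets. Put
\[
E=\exp\big(\Re(\kappa F)+h\big).
\]
Then $E\circ\gamma=|\chi_n(\gamma)|E$, so $|v|/E$ is a continuous function on $\Sigma$. By Lemma~\ref{L:local}, and because $v$ is not constant, we can multiply $v$ by a scalar so that
\begin{equation}\label{E:norm}
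\sup_{\Sigma\setminus S}\frac{|\partial v|+|\bar\partial v|}{\sigma E}
=\sup_{\Sigma\setminus S}\frac{|\varphi|+|\psi|}{\sigma e^h}=1 .
\end{equation}

\subsection{Integration along rays}
We first recover $v$ from its differential by integrating in the direction in which $E$ decays.

\begin{Lem}\label{L:ray}
We have $|v|\le C\ell^{k+1}E$ on each $U_q$, and $|v|\le C\tau^{-1}E$ outside these discs. In particular $|v|\le C\tau^{-1/2}E$ everywhere.
\end{Lem}

\begin{proof}
Given $x\in\tS$, choose a path $c:[0,\infty)\to\tS$ with $c(0)=x$ and
\[
\kappa F(c(t))=\kappa F(x)-\tau t .
\]
This is a straight ray of unit speed for the complete flat metric $|a|^2$. If it hits a zero of $a$, continue it along any outgoing branch.

Fix $\delta>0$ so small that a path of flat length $\delta$ which meets the inner disc at $q$ stays in $U_q$. Such short paths have bounded diameter, so $|h(c(t))-h(x)|\le C(1+t)$. For large $\tau$ this gives $E(c(t))\le Ce^{-\tau t/2}E(x)$. Since $|v|/E$ is bounded, $v(c(t))\to0$. By \eqref{E:norm},
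\begin{equation}\label{E:rayint}
|v(x)|\le CE(x)\int_0^\infty e^{-\tau t/2}\,b(c(t))\,dt,\qquad b=\sigma/|a| .
\end{equation}

Outside the inner discs $b\le C$. On $U_q$ we have $|a|=m|z|^{2k}$. Considering $|z|\ge\ell$ and $|z|\le\ell$ separately, we find
\[
b\le C\ell^{-k}\big(1+(\tau|z|^m)^{-s}\big),\qquad s=\frac{2k+\theta}{2k+1}<1 .
\]
Along a segment of $c$ in $U_q$ we have $z^m=w_0-t$ for some $w_0\in\C$, and so $|z|^m\ge|t-\Re w_0|$.

It follows that the part $0\le t\le\delta$ of the integral in \eqref{E:rayint} is at most $C\tau^{-1}$ if this segment misses the inner discs. Otherwise the segment lies in one $U_q$, and the integral is at most
\[
C\ell^{-k}\tau^{-1}\sup_{t_0\in\R}\int_0^\infty e^{-t/2}\big(1+|t-t_0|^{-s}\big)\,dt\le C\ell^{k+1}.
\]
Note that $\tau^{-1}\le\ell^{k+1}\le\tau^{-1/2}$. The same estimates bound the part $j\delta\le t\le(j+1)\delta$ by $Ce^{-j\tau\delta/2}$. The sum of these terms over $j\ge1$ is $O(\tau^{-1})$.
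\end{proof}

\subsection{The potential term}
The right hand side of \eqref{E:eq} is singular at the cusps. It is nevertheless small, because $v$ vanishes there. Put $\varepsilon=(\log\tau)^{-2}$.

\begin{Lem}\label{L:source}
On $U_q$ we have $\rho|v|\le C\varepsilon\,\ell^{k+\theta}|z|^{-1-\theta}E$.
\end{Lem}

\begin{proof}
If $q$ is not a cusp, Lemmas~\ref{L:local} and~\ref{L:ray} give
\[
\rho|v|/E\le C\ell^{k+1}|z|^{-2\theta}\le C\ell^{1-\theta}\cdot\ell^{k+\theta}|z|^{-1-\theta},
\]
and $\ell^{1-\theta}\le C\varepsilon$.

Let $q$ be a cusp. For $|z|\ge\ell$ the same lemmas give
\[
\rho|v|/E\le C\,\frac{\ell^{1-\theta}}{|z|^{1-\theta}\log^2|z|}\cdot\ell^{k+\theta}|z|^{-1-\theta}.
\]
The fraction is at most $C(\log\ell)^{-2}\le C\varepsilon$ for $\ell\le|z|\le2R$.

On $|z|\le\ell$ the function $E$ varies by a bounded factor, and $\sigma\le C\ell^{k+\theta}|z|^{-\theta}$. Integrating \eqref{E:norm} radially from $v(q)=0$ yields
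\[
|v|\le C\ell^{k+\theta}|z|^{1-\theta}E .
\]
It remains to multiply by $\rho\le C|z|^{-2}(\log\ell)^{-2}$.
\end{proof}

\subsection{Passage to the limit}
Fix a lift of $U_q$ and identify $\varphi,\psi$ with their coefficients in the coordinate $z$. By \eqref{E:eq} and \eqref{E:phipsi},
\[
|\partial_{\bar z}\varphi|+|\partial_z\psi|\le C\rho|v|/E .
\]
Let $\varphi^e$ be the Cauchy transform over $U_q$ of $\partial_{\bar z}\varphi$, and $\psi^e$ the conjugate Cauchy transform of $\partial_z\psi$. Since $0<\theta<1$,
\[
\int_\C|y|^{-1-\theta}|z-y|^{-1}\,dA(y)=C|z|^{-\theta}.
\]
So Lemma~\ref{L:source} gives decompositions
\begin{equation}\label{E:split}
\begin{gathered}
\varphi=\varphi^h+\varphi^e,\qquad \psi=\psi^h+\psi^e,\\
|\varphi^e|+|\psi^e|\le C\varepsilon\,\ell^{k+\theta}|z|^{-\theta}\le C\varepsilon\sigma .
\end{gathered}
\end{equation}
Here $\varphi^h$ is holomorphic and $\psi^h$ is antiholomorphic on the punctured disc. Both are bounded by $C\sigma=O(|z|^{-\theta})$, so the singularity at $q$ is removable. By the maximum principle they are bounded on $U_q$ uniformly in $n$.

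On a fixed disc whose closure does not meet the preimage of $S$, the function $\rho$ is bounded. There the same construction and Lemma~\ref{L:ray} give error terms $O(\tau^{-1/2})$.

By Montel's theorem and a diagonal argument, we may pass to a subsequence along which
\[
\varphi\to\varphi_\infty,\qquad\psi\to\psi_\infty
\]
locally uniformly away from the preimage of $S$. The limits are a holomorphic and an antiholomorphic one-form on all of $\tS$, and the forms $\varphi^h,\psi^h$ converge to them locally uniformly on each lift of $U_q$. They have characters $\chi^+$ and $\chi^-$. Since $\sigma\to|z|^k$ on $U_q\setminus\{q\}$, both vanish at $q$ to order at least $k$. Therefore
\begin{equation}\label{E:inV}
\varphi_\infty\in V(\chi^+),\qquad \overline{\psi_\infty}\in V(\overline{\chi^-}).
\end{equation}

\subsection{The matching conditions}
Again fix a lift of $q\in S$. For each of the $m$ solutions of $\zeta^m=-1$, we have $\kappa F=\kappa F(q)-\tau t^m$ on the segment $z=t\zeta$, $0\le t\le R$. We integrate
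\[
dv=e^{\kappa F}\varphi+e^{\bar\kappa\bar F}\psi
\]
along this segment and divide by $e^{\Re(\kappa F(q))}$. By Lemma~\ref{L:ray} the endpoint $t=R$ contributes $O(e^{-\tau R^m})$. By \eqref{E:split} the terms $\varphi^e,\psi^e$ contribute $O(\varepsilon\ell^{k+1})$. With $\eta=e^{i\Im(\kappa F(q))}$ we obtain
\begin{multline}\label{E:match}
-e^{-\Re(\kappa F(q))}v(q)\\
=\int_0^Re^{-\tau t^m}\Big(\eta\zeta\,\varphi^h(t\zeta)+\bar\eta\bar\zeta\,\psi^h(t\zeta)\Big)dt+o(\ell^{k+1}).
\end{multline}
The left hand side does not depend on $\zeta$.

\begin{Lem}\label{L:nonzero}
The forms $\varphi_\infty$ and $\psi_\infty$ are not both zero.
\end{Lem}

\begin{proof}
Suppose both are zero. Then $(|\varphi|+|\psi|)/(\sigma e^h)\to0$ uniformly outside the inner discs. On the inner disc at $q$, Taylor's formula gives
\[
\varphi^h=\sum_{j<k}\varphi_jz^j+o(1)|z|^k,\qquad
\psi^h=\sum_{j<k}\psi_j\bar z^j+o(1)|z|^k .
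\]
The numbers $I_j=\int_0^Re^{-\tau t^m}t^j\,dt$ are comparable to $\ell^{j+1}$. Hence \eqref{E:match} reads
\[
-e^{-\Re(\kappa F(q))}v(q)=\sum_{j<k}I_j\big(\eta\varphi_j\zeta^{j+1}+\bar\eta\psi_j\zeta^{-j-1}\big)+o(\ell^{k+1}).
\]

Because $m=2k+1$, the functions $\zeta\mapsto\zeta^i$, $-k\le i\le k$, are pairwise orthogonal on the set $\{\zeta^m=-1\}$. Taking inner products with $\zeta^{\pm(j+1)}$, we find
\[
|\varphi_j|+|\psi_j|=o(\ell^{k-j}),\qquad 0\le j<k .
\]
So $|\varphi^h|+|\psi^h|=o(1)(|z|+\ell)^k$ on the inner disc. Together with \eqref{E:split}, this shows that the supremum in \eqref{E:norm} tends to zero. But that supremum equals one.
\end{proof}

\begin{Rem}
This is where the even order of the zeros of $a$ is used. At a simple zero one has $m=2$, the functions $\zeta$ and $\zeta^{-1}$ are proportional, and the matching condition couples $\varphi$ to $\psi$.
\end{Rem}

\subsection{Proof of Theorem~\ref{T:limit}}
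Apply \eqref{E:match} at a lift $q$ of the cusp $x_0$. Here $k=0$, $m=1$, $\zeta=-1$ and $v(q)=0$. Since $\varphi^h$ and $\psi^h$ are uniformly Lipschitz on the inner disc, we get
\[
\eta\varphi^h(0)+\bar\eta\psi^h(0)=o(1).
\]
As $|\eta|=1$, it follows that
\begin{equation}\label{E:cuspcond}
|\varphi_\infty(q)|=|\psi_\infty(q)| .
\end{equation}

If both limits are non-zero, \eqref{E:inV} shows that $\chi^+$ and $\overline{\chi^-}$ lie in $\Theta$. If $\psi_\infty=0$, then $\varphi_\infty\ne0$ by Lemma~\ref{L:nonzero}, and $\varphi_\infty(q)=0$ by \eqref{E:cuspcond}. Thus $\chi^+\in\Theta_0$. In the same way $\varphi_\infty=0$ implies $\overline{\chi^-}\in\Theta_0$. In every case $(\chi^+,\chi^-)\in\cB$. \hfill$\square$

\section{Analytic continuation and the unitary characters}\label{S:cont}

We use the following standard facts about complex analytic sets \cite{Ch}.
\begin{itemize}
\item A compact analytic subset of an open set in $\C^n$ is finite, and the maximum principle holds on irreducible analytic sets.
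\item An analytic set of pure codimension at most one meets a two-dimensional affine plane in a set without isolated points.
\item Given an analytic set of codimension at least two and any point, there is a two-dimensional affine plane through that point in which a punctured neighbourhood of the point misses the set.
\end{itemize}

\subsection{Hypersurfaces reach infinity}

\begin{Lem}\label{L:unbounded}
Let $Y\subset\C^2$ be a non-empty closed analytic set without isolated points. Then $w_1+\bar w_2$ is unbounded on $Y$.
\end{Lem}

\begin{proof}
If $|w_1+\bar w_2|\le C$ on $Y$, then $\Re(w_1w_2)\le C|w_1|-|w_1|^2$ on $Y$. So $e^{w_1w_2}$ tends to zero at infinity on $Y$, and its modulus attains a maximum on each irreducible component. It is therefore a non-zero constant on that component. This forces the component to be compact, hence a point.
\end{proof}

\subsection{Proof of Theorem~\ref{T:codim}}
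The set $\cC_\lambda$ is analytic by Proposition~\ref{P:analytic}. Suppose that its preimage in $\cH$ has an irreducible component $Z$ of codimension at most one, and pick $\omega_0\in Z$. Apply Lemma~\ref{L:unbounded} to the intersection of $Z$ with the plane $\omega_0+\C a+\C\bar a$. We obtain points
\[
\omega_n=\omega_0+w_{1,n}a+w_{2,n}\bar a\in Z,\qquad
\kappa_n:=w_{1,n}+\bar w_{2,n},\quad|\kappa_n|\to\infty .
\]
The forms
\begin{align*}
\omega_n-\kappa_na-\omega_0&=w_{2,n}\bar a-\bar w_{2,n}a,\\
\omega_n-\bar\kappa_n\bar a-\omega_0&=w_{1,n}a-\bar w_{1,n}\bar a
\end{align*}
have zero real part. So the characters of $\omega_n-\kappa_na$ and $\omega_n-\bar\kappa_n\bar a$ lie in the compact set $\chi_{\omega_0}T_u$. Along a subsequence they converge to some $\chi^+$ and $\chi^-$.

Let $B\subset\cH$ be the set attached to $(\chi^+,\chi^-)$ in Lemma~\ref{L:codim}. Choose a two-dimensional linear subspace $P\subset\cH$ and $r>0$ such that the sphere $\{\xi\in P:|\xi|=r\}$ misses $B$.

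The analytic set $(Z-\omega_n)\cap P$ contains the origin as a non-isolated point. It must meet the sphere, for otherwise its part inside the sphere would be compact and hence finite. Let $\xi_n$ be a point of intersection, and pass to a subsequence with $\xi_n\to\xi$.

Theorem~\ref{T:limit}, applied to $\chi_{\omega_n+\xi_n}\in\cC_\lambda$ and the same $\kappa_n$, gives $(\chi^+\chi_\xi,\chi^-\chi_\xi)\in\cB$. Thus $\xi\in B$, although $\xi$ lies on the sphere. This is a contradiction. \hfill$\square$

\subsection{Proof of Theorem~\ref{T:main}}
Each $\cC_\lambda$ is cut out of $\cC$ by one equation, so Theorem~\ref{T:codim} implies
\begin{equation}\label{E:dimC}
\dim_\C\cC\le2g-1 .
\end{equation}
In suitable local holomorphic coordinates, $T_u\times\R\subset T\times\C$ is the inclusion $\R^{2g+1}\subset\C^{2g+1}$. Consider the real analytic set
\[
\cC_\R=\cC\cap(T_u\times\R).
\]
If its dimension were at least $2g$, it would contain the image of a real analytic immersion of an open subset of $\R^{2g}$. This immersion extends to a holomorphic immersion of an open subset of $\C^{2g}$. By the identity theorem, the local defining functions of $\cC$ vanish on the extended image, contradicting \eqref{E:dimC}. Hence $\dim_\R\cC_\R\le2g-1$.

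For unitary $\chi$ the twisted Laplacian is self-adjoint and non-negative. So $\cE_\Lambda$ is the projection to $T_u$ of the compact semianalytic set $\cC_\R\cap(T_u\times[0,\Lambda])$. It is therefore compact and subanalytic, of dimension at most $2g-1$ \cite{BM}. In particular it is nowhere dense and has measure zero. The union of the $\cE_\Lambda$ over positive integers $\Lambda$ contains every unitary character that admits a cusp form. \hfill$\square$

\begin{Rem}
The bound $2g-1$ is attained for $g=1$. Take the hyperbolic metric on $(\C\setminus\Z[i])/\Z[i]$. The reflection $z\mapsto\bar z$ fixes the cusp and every character with $\chi(i)=1$. Odd functions have vanishing constant term, so on them the Laplacian has discrete spectrum. Hence each unitary character on this circle admits infinitely many cusp forms.
\end{Rem}

\section{Application to cyclic covers}\label{S:covers}

\subsection{Torsion points on the exceptional set}
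Put $n=2g$ and identify $T_u$ with $\R^n/\Z^n$. The preimage of $\cE_\Lambda$ in $[0,1]^n$ is a compact subanalytic set of dimension at most $n-1$. By analytic cell decomposition \cite{DM}, it is a finite union of cells. A cell of dimension $d$ is the graph of a real analytic map over a connected open subset of a coordinate $d$-plane, and the boundary of that subset has measure zero.

\begin{Lem}\label{L:count}
Each cell either lies in a hyperplane $\{p\cdot x=c\}$ with $p\in\Z^n\setminus\{0\}$ and $c\in\R$, or contains $o(N^{n-1})$ points of $N^{-1}\Z^n$.
\end{Lem}

\begin{proof}
A cell of dimension $d\le n-2$ contains $O(N^{d})$ such points. Consider the graph of an analytic function $f$ on a connected open set $U\subset[0,1]^{n-1}$. If all partial derivatives of $f$ are rational constants, we are in the first case. Otherwise some $\partial_jf$ is irrational almost everywhere.

Fix an integer $M\geq1$. Choose a finite union $Q\subset U$ of closed cubes with $\operatorname{vol}(U\setminus Q)<1/M$, such that $i\,\partial_jf\notin\Z$ on $Q$ for $1\le i\le M$. Uniformly for $x\in Q$ and these $i$,
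\[
Nf(x+ie_j/N)-Nf(x)=i\,\partial_jf(x)+O(1/N).
\]
For large $N$ the right hand side is not an integer. So two points of $Q\cap N^{-1}\Z^{n-1}$ at which $Nf$ is an integer cannot differ by $ie_j/N$ with $1\le i\le M$.

Counting along lines parallel to $e_j$, there are at most $CN^{n-1}/M$ such points in $Q$ for large $N$, with $C$ independent of $M$. The same bound holds for all the lattice points in $U\setminus Q$. Since $M$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{T:covers}}
The cusp forms with a given eigenvalue on the cover attached to a cyclic subgroup $G\subset T_u$ decompose under the deck group into cusp forms on $X$ with characters in $G$. So if $G\setminus\{1\}$ misses $\cE_\Lambda$, all cusp forms with eigenvalue at most $\Lambda$ are pulled back from $X$.

For prime $N$ there are $(N^n-1)/(N-1)\ge N^{n-1}$ subgroups of order $N$, and each non-trivial $N$-torsion point lies in exactly one of them. The cells of the second kind in Lemma~\ref{L:count} therefore affect $o(N^{n-1})$ subgroups.

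A hyperplane $\{p\cdot x=c\}$ contains a point of $N^{-1}\Z^n$ only if $Nc\in\Z$. For large primes $N$ this forces $c\in\Z$. The point then lies in the subgroup $\{x\in\R^n/\Z^n:p\cdot x\in\Z\}$. For large $N$ this group contains $(N^{n-1}-1)/(N-1)=O(N^{n-2})$ subgroups of order $N$. Hence only $o(N^{n-1})$ subgroups are affected in total. \hfill$\square$

\end{document}
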